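\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\ZPP}{\mathsf{ZPP}}
\newcommand{\ZPTIME}{\mathsf{ZPTIME}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Nearly Tight Lower Bounds for Geometric Piercing:\\
Lines, Segments, $\eps$-Nets, and Art Galleries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The greedy algorithm pierces $n$ geometric objects of constant complexity with $O(\log n)$ times the optimal number of points. Much better ratios are known for axis-aligned boxes and for fat objects. We show that greedy is nearly optimal already for lines in the plane. One construction, a random sample of an integer grid, gives the following results.
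\begin{itemize}
\item \emph{Minimum piercing set} for lines, segments, triangles, or arbitrarily oriented rectangles in $\R^2$ has no polynomial-time $(\log n)^{1-\eta}$-approximation for any constant $\eta>0$, unless $\NP=\ZPP$. Under a slightly stronger assumption the lower bound is $\Omega(\log n/(\log\log n)^2)$. The previous bounds that we know of only exclude a PTAS.
\item The same bounds hold for the \emph{art gallery problem} with point guards in a simple polygon without holes.
\item \emph{Weak $\eps$-nets} for lines in $\R^2$ can require $\Omega(\frac1\eps\log\frac1\eps/\log\log\frac1\eps)$ points, within a $\log\log$ factor of the upper bound. This improves the $\Omega(\frac1\eps\sqrt{\log\frac1\eps/\log\log\frac1\eps})$ bound of Balogh and Samotij, which is for strong nets.
\item \emph{Covering points by lines} has no polynomial-time constant-factor approximation unless $\NP=\ZPP$. It has no $(\log n)^{1/2-\eta}$-approximation unless $\NP$ has zero-error quasi-polynomial-time algorithms.
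\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about piercing thin objects of arbitrary orientation, and about three classical problems that are closely tied to it. All logarithms are in base~2.

\paragraph{Minimum piercing set (MPS).}
The input is a family of $n$ objects, and the task is to find as few points as possible so that each object contains one of them. For objects of constant description complexity this is a set cover instance of polynomial size, so greedy has ratio $O(\log n)$. A long line of work uses geometry to do better. Fat objects admit a PTAS~\cite{Chan03}, and axis-aligned rectangles admit ratio $O(\log\log\OPT)$ by LP rounding with small $\eps$-nets~\cite{AES10}. Bhore and Chan~\cite{BC25} recently obtained ratios $O(1)$ for fat objects and $O(\log\log\OPT)$ for boxes in near-linear time, also under updates. They ask for which families of objects a sublogarithmic ratio can be achieved quickly.

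Their method speeds up an existing polynomial-time algorithm. For lines and segments there has been no sublogarithmic algorithm to speed up. Megiddo and Tamir~\cite{MT82} proved in 1982 that piercing lines is NP-hard, and APX-hardness followed~\cite{KAR00,BHN01}. Kumar, Arya, and Ramesh~\cite{KAR00} proved nearly logarithmic hardness for abstract set systems in which two sets share at most one element, but those systems need not be realizable by lines. We know of no superconstant lower bound for the geometric problem.

\begin{center}
\emph{Can lines or segments be pierced with a constant, or even a $\sqrt{\log n}$, approximation ratio?}
\end{center}

\paragraph{Contributions to MPS.}
\begin{itemize}
\item For lines in $\R^2$ we rule out ratio $(\log n)^{1-\eta}$ unless $\NP=\ZPP$. We also rule out ratio $c\log n/(\log\log n)^2$, for some constant $c>0$, unless $\NP\subseteq\ZPTIME(n^{O(\log\log n)})$ (Theorem~\ref{thm:lines}).
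\item The same holds for segments, triangles, and arbitrarily oriented rectangles (Corollary~\ref{cor:thin}). So the ratios of~\cite{BC25} do not extend to these objects, even with polynomial running time.
\end{itemize}

\paragraph{$\eps$-nets.}
A \emph{weak $\eps$-net} for a finite set $P\subset\R^2$ with respect to lines is a set of points that meets every line containing at least $\eps|P|$ points of $P$. The net is \emph{strong} if it is a subset of $P$. Strong nets of size $O(\frac1\eps\log\frac1\eps)$ always exist~\cite{HW87}. Alon~\cite{Alon12} proved the first superlinear lower bound, with an extra factor of inverse-Ackermann type. Balogh and Solymosi~\cite{BSo18} raised the factor to $(\log\frac1\eps)^{1/3-o(1)}$ for strong nets, with a smaller factor for weak nets. Balogh and Samotij~\cite{BSa20} reached $\sqrt{\log\frac1\eps/\log\log\frac1\eps}$ for strong nets. (For recent lower bounds with respect to general convex sets, see~\cite{BBZ26}.)

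\begin{center}
\emph{How close do lines come to the general upper bound?}
\end{center}

\paragraph{Contribution to $\eps$-nets.}
\begin{itemize}
\item Even weak nets can require $\Omega(\frac1\eps\log\frac1\eps/\log\log\frac1\eps)$ points (Theorem~\ref{thm:net}). This result is unconditional.
\end{itemize}

\paragraph{Art galleries and point-line cover.}
In the \emph{art gallery problem} we place as few guards as possible, anywhere in a polygon, so that every point of the polygon is seen. The problem is $\Omega(\log n)$-hard to approximate for polygons with holes, and APX-hard for simple polygons~\cite{ESW01,BHN01}. Ratio $O(\log\OPT)$ is achievable under general-position assumptions~\cite{BM17}. For guards restricted to the boundary of a simple polygon, ratio $O(\log\log\OPT)$ is achievable~\cite{KK11}.

In \emph{point-line cover} we cover $n$ given points by as few lines as possible. This problem too has been stuck between APX-hardness and the greedy ratio~\cite{KAR00,DJ15}. It is dual to piercing lines in the \emph{projective} plane, where one point can pierce a whole class of parallel lines. That difference matters here.

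\begin{center}
\emph{Does either problem have a constant-factor approximation?}
\end{center}

\paragraph{Contributions to art galleries and point-line cover.}
\begin{itemize}
\item Both bounds for MPS carry over to point guards in simple polygons (Corollary~\ref{cor:gallery}).
\item Point-line cover is hard to approximate within every constant. Under a quasi-polynomial assumption it is hard within $\Omega(\sqrt{\log n}/(\log\log n)^{3/2})$ (Theorem~\ref{thm:plc}). For this problem a gap to the greedy ratio remains.
\end{itemize}

\paragraph{Techniques.}
Following Balogh and Solymosi~\cite{BSo18}, we take a random subset of a grid and analyze it with \emph{containers}~\cite{KW82,BMS15,ST15}. Our grids have the elongated shape used by Elekes~\cite{Ele97}. In~\cite{BSo18,BSa20} the sample is so sparse that the $k$-point lines of interest almost never contain a further point. This leads to $k\le\sqrt{\log n}$.

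We sample about one point per grid line, so that some lines receive about $\log n/\log\log n$ points, and we change the order of the argument. We first fix a candidate piercing set $Y$. By counting, $Y$ misses most grid lines. We then expose the sample and look for a rich line among those that $Y$ misses.

The difficulty is the union bound over $Y$, which costs $\Theta(\log n)$ bits per point. To pay for it, we need a random point to behave badly with only polynomially small probability. This is false as stated, because $Y$ can block whole regions of the grid. A spectral argument (Lemma~\ref{lem:net}) shows that, up to polynomially small errors, there are very few possibilities for those regions. The sample is well distributed with respect to all of them at once.

For hardness, each variable of a label cover instance gets its own block of the grid, and each constraint gets lines through two blocks. The combinatorial gadget is in the tradition of the reductions for set cover and hypergraph vertex cover~\cite{LY94,DGKR05}. A piercing set may imitate different labelings in different parts of a block. We extract a single labeling by choosing one point from every block in a correlated way (Lemma~\ref{lem:decode}). The containers are built from scratch. The only substantial results that we import are the PCP theorems in Fact~\ref{fact:lc}.

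\section{Patterns and Grids}

In this section we define the combinatorial problem that will be embedded, and the grid that will hold it.

\subsection{Pattern systems}

\begin{definition}
A \emph{pattern system} consists of disjoint sets $U,V$ of $N$ \emph{variables} each, a set $[M]$ of \emph{types}, and a finite set of \emph{constraints} with a probability distribution $\nu$. A constraint $e$ has endpoints $u\in U$ and $v\in V$; we write $e=uv$. It also has a family $\PP_e$ of pairs $(A,B)$ of subsets of $[M]$, closed under enlarging $A$ or $B$. Every variable is an endpoint with probability exactly $1/N$.
\begin{itemize}
\item A \emph{transversal of width $d$} assigns to each variable $w$ a set $T_w$ of at most $d$ types, so that for every $e=uv$ and $(A,B)\in\PP_e$ we have $A\cap T_u\ne\emptyset$ or $B\cap T_v\neq\emptyset$.
\item The system is \emph{evadable} if there are sets $J_w\subseteq[M]$ such that, with probability at least $1/2$ over $e=uv$, we have $|J_u|,|J_v|\ge M/2$ and $(J_u,J_v)\notin\PP_e$.
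\end{itemize}
\end{definition}

A \emph{label cover} instance is a bipartite multigraph with an alphabet $\Sigma$ and a map $\pi_e:\Sigma\to\Sigma$ for each edge. A labeling $(a_w)$ satisfies $e=uv$ if $\pi_e(a_u)=a_v$. The \emph{value} is the largest fraction of edges that one labeling satisfies.

\begin{fact}\label{fact:lc}
A 3-CNF formula of size $s$ can be converted into a label cover instance whose value is $1$ if the formula is satisfiable and at most $\delta$ otherwise, with either of the following sets of parameters.
\begin{enumerate}
\item[(a)] {\rm\cite{ALMSS98,Raz98}} For any $\delta\in(0,\frac12)$: $|\Sigma|=\delta^{-O(1)}$, with size and time $s^{O(\log(1/\delta))}$.
\item[(b)] {\rm\cite{MR10,DS14}} For $\delta=(\log s)^{-3}$ and any constant $\eta>0$: $\log|\Sigma|=O((\log s)^\eta)$, with size and time polynomial in $s$.
\end{enumerate}
\end{fact}

Part (b) combines two theorems. Moshkovitz and Raz~\cite{MR10} achieve soundness $\delta_0$ with $\log|\Sigma|=\delta_0^{-O(1)}$, in time polynomial in $s$ and $|\Sigma|$. Dinur and Steurer~\cite{DS14} show that $r$-fold parallel repetition reduces the value from at most $\delta_0$ to at most $(4\delta_0)^{r/4}$. Take $\delta_0$ to be a small negative power of $\log s$, and $r$ a large constant.

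\begin{lemma}\label{lem:pattern}
Given a label cover instance with $N$ edges and an integer $M\geq2$, we can sample in polynomial time a pattern system with parameters $N,M$ and polynomial-time membership tests for the families $\PP_e$, such that:
\begin{enumerate}
\item[(i)] if the value is $1$, the system has a transversal of width $d=\lceil\log|\Sigma|\rceil+2$;
\item[(ii)] if the value is below $1/(2M^2)$, then with probability at least $1-2^{-M}$ the system is not evadable.
\end{enumerate}
\end{lemma}
\begin{proof}
Replace each vertex by as many copies as its degree. These copies are the variables. To draw a constraint, pick a uniform edge and then a uniform copy of each endpoint. Each variable appears with probability $1/N$. The value is unchanged, because a labeling of the copies is a randomized labeling of the original graph.

For each label $a$, let $T_a$ be the set formed by $d$ independent uniform types. Put $(A,B)$ in $\PP_e$ if, for every $a\in\Sigma$,
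\[ T_a\cap A\neq\emptyset\quad\text{or}\quad T_{\pi_e(a)}\cap B\ne\emptyset. \]
A labeling $(a_w)$ of value $1$ gives the transversal $(T_{a_w})$. This proves (i).

For $J\subseteq[M]$, let the \emph{list} of $J$ be $\{a:T_a\cap J=\emptyset\}$. If $|J|\ge M/2$, the list has $M$ or more labels with probability at most $(|\Sigma|2^{-d})^M\le4^{-M}$. So with probability at least $1-2^{-M}$, all such lists have fewer than $M$ labels.

Suppose that this holds and that sets $J_w$ witness evadability. Give each variable $w$ a uniform label from the list of $J_w$, or any label if the list is empty. If $(J_u,J_v)\notin\PP_e$, then some $a$ is in the list of $J_u$ while $\pi_e(a)$ is in the list of $J_v$. So the expected satisfied weight is at least $1/(2M^2)$.
\end{proof}

\subsection{The grid}

From now on, $Q$ is an integer larger than a suitable absolute constant, and $o(1)$ refers to $Q\to\infty$. We fix a pattern system with
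\begin{equation}\label{eq:range}
N\le Q,\qquad M\le\frac{\log Q}{25\log\log Q}.
\end{equation}
An integer $m\ge Q^{16}$ will be chosen later. Set
\[ h=Q^6,\quad X=Q^{17},\quad H=mX,\quad G=hH,\qquad
\gamma=\frac1{20M},\quad\theta=(\log Q)^{-5},\quad\varphi_0=\frac{4^{-M}}{10}. \]
By~\eqref{eq:range} we have $\theta^{2M}\ge Q^{-0.4}$, and hence
\begin{equation}\label{eq:phi}
\varphi_0\,\theta^{2M}\ge Q^{-1/2}.
\end{equation}

Number the variables of $U$ by $k_u=1,\dots,N$. Choose distinct integers $k_v\in[1,2Q^5]$ for $v\in V$ so that the three points $(k_{u_i},k_{v_i})$ are not collinear whenever $u_1,u_2,u_3$ are distinct and $v_1,v_2,v_3$ are distinct. A greedy choice works, since each new $k_v$ must avoid fewer than $N^5+N$ values. Let $\Lambda=20Q^5H$ and $y_w=k_w\Lambda$. The \emph{block} of a variable is the following set of $G$ integer points:
\[ \Omega_u=[0,h)\times[y_u,y_u+H)\quad(u\in U),\qquad
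\Omega_v=[X,X+h)\times[y_v,y_v+H)\quad(v\in V). \]
Let $\LL_{uv}$ be the set of lines $y=ax+b$, with $a,b$ integers, that contain $h$ points of $\Omega_u$ and $h$ points of $\Omega_v$. We call these \emph{grid lines}, and we write $\LL_e=\LL_{uv}$ for a constraint $e=uv$.

\begin{lemma}\label{lem:grid}\leavevmode
\begin{enumerate}
\item[(i)] We have $0.97mH\le|\LL_{uv}|\le mH$. The lines of $\LL_{uv}$ have at most $2m$ slopes, with at most $H$ lines of each slope. In particular, a point of $\R^2$ lies on at most $2m$ of them.
\item[(ii)] For every point $z$ of the projective plane, the constraints $e$ such that $z$ lies on a line of $\LL_e$ have total probability at most $2/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A line $\ell$ with integer coefficients is specified by two integers $\ell(0)\equiv\ell(X)\pmod X$. Exactly $mH$ such lines have $\ell(0)\in[y_u,y_u+H)$ and $\ell(X)\in[y_v,y_v+H)$. Their slopes satisfy $|aX-(y_v-y_u)|<H$, which gives the upper bounds.

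These slopes also satisfy $|a|h\le41Q^{10}Hh/X\le H/200$. So such a line is in $\LL_{uv}$ as soon as $\ell(0)$ and $\ell(X)$ are at least $H/200$ from the ends of their ranges. This leaves at least $(0.99H-3)(0.99m-2)\ge0.97mH$ lines.

(ii) Suppose that lines $\ell_i\in\LL_{u_iv_i}$, for three disjoint pairs $u_iv_i$, pass through $z$. Then the points $(p_i,q_i)=(\ell_i(0),\ell_i(X))$ are collinear, so
\[ (p_2-p_1)(q_3-q_1)-(p_3-p_1)(q_2-q_1)=0. \]
Replacing $(p_i,q_i)$ by $(y_{u_i},y_{v_i})$ changes the left side by at most $2(4Q^5\Lambda H+H^2)<\Lambda^2$. But after the replacement it is a nonzero integer multiple of $\Lambda^2$, a contradiction. So the pairs $uv$ in question contain no matching of size~3. By K\H{o}nig's theorem, two variables cover all of them.
\end{proof}

\subsection{Containers}

We will maintain a \emph{container} $C_{w,j}\subseteq\Omega_w$ for each variable $w$ and type $j$. Informally, it is the region where points of type $j$ are still available. A line $\ell\in\LL_{uv}$ is \emph{dense} in $C_{w,j}$, for $w\in\{u,v\}$, if it contains at least $\gamma h$ points of $C_{w,j}$. Its \emph{profile} is $(A(\ell),B(\ell))$, where $A(\ell)$ is the set of types $j$ such that $\ell$ is dense in $C_{u,j}$, and $B(\ell)$ is defined in the same way for $v$. We write $\LL_{uv}(A,B)$ for the set of lines of $\LL_{uv}$ with $A(\ell)\supseteq A$ and $B(\ell)\supseteq B$.

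Give each pair $(e,\ell)$ with $\ell\in\LL_e$ the \emph{mass} $\nu(e)/(mH)$. The total mass is between $0.97$ and~$1$.

\begin{lemma}\label{lem:decode}
Suppose that $\sum_{w,j}|\Omega_w\setminus C_{w,j}|\le0.03NMG$, and that the pairs $(e,\ell)$ in which the profile of $\ell$ belongs to $\PP_e$ have mass at most $0.2$. Then the system is evadable.
\end{lemma}
\begin{proof}
For $p\in\Omega_w$ let $J(p)=\{j:p\in C_{w,j}\}$. Spread the mass of each pair $(e,\ell)$ evenly over the $h^2$ quadruples $(e,\ell,p,p')$ with $p\in\ell\cap\Omega_u$ and $p'\in\ell\cap\Omega_v$. We discard three kinds of quadruples.
\begin{itemize}
\item The profile of $\ell$ is in $\PP_e$. These have mass at most $0.2$.
\item $J(p)\not\subseteq A(\ell)$ or $J(p')\not\subseteq B(\ell)$. By the definition of density, these have mass at most $2M\gamma=0.1$.
\item $|J(p)|<M/2$ or $|J(p')|<M/2$. By the first hypothesis, at most $0.06NG$ grid points have $|J(\cdot)|<M/2$. By Lemma~\ref{lem:grid}(i), each grid point occurs in quadruples of total mass at most $2/(NG)$. So these have mass at most $0.12$.
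\end{itemize}
The remaining quadruples have mass at least $0.55$. Each of them has $|J(p)|,|J(p')|\ge M/2$, and $(J(p),J(p'))\notin\PP_e$ because $\PP_e$ is closed upward.

We now choose one point $p_w$ in every block. Pick uniform columns $x\in[0,h)$ and $x'\in[X,X+h)$. Let $\Delta=x'-x$, and pick a uniform residue $\rho$ modulo $\Delta$. Independently for each variable $w$, let $p_w$ be uniform among the points of $\Omega_w$ that lie in column $x$ (if $w\in U$) or $x'$ (if $w\in V$) and have height congruent to $\rho$.

Consider a quadruple $(e,\ell,p,p')$ with $e=uv$. Since $\ell$ has integer slope, the heights of $p$ and $p'$ are congruent modulo the distance $\Delta$ between their columns. Therefore
\[ \Pr[(p_u,p_v)=(p,p')]\ \ge\ \frac1{h^2\Delta}\Big(\frac{\Delta}{H+\Delta}\Big)^2\ \ge\ \frac{0.99}{h^2mH}. \]
For a fixed $e$, distinct quadruples have distinct pairs $(p,p')$. So the sets $J_w=J(p_w)$ meet the evadability condition on constraints of expected total probability at least $0.99\cdot0.55>1/2$.
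\end{proof}

Containers will shrink by losing level sets of the following kind. For a function on a block, $\mathbb{E}$ denotes its average over the block.

\begin{lemma}\label{lem:level}
Let $g:\Omega_w\to[0,1]$ and $C\subseteq\Omega_w$ satisfy $\mathbb{E}[g\mathbf{1}_C]\ge\sigma\ge Q^{-0.6}$. Then there is a power of two $\lambda\in[2/Q,1]$ such that $R=\{p\in C:g(p)\ge\lambda\}$ satisfies $\lambda|R|\ge\sigma G/(4\log Q)$. In particular, $|R|\ge G/Q$.
\end{lemma}
\begin{proof}
Points with $g(p)<4/Q$ contribute at most $\sigma/2$ to the average. For any other point, some power of two in $[2/Q,1]$ lies between $g(p)/2$ and $g(p)$. So the sum of $\lambda|R|$ over the at most $\log Q$ choices of $\lambda$ is at least $\sigma G/4$.
\end{proof}

\section{Embedding Pattern Systems into Lines}\label{sec:embed}

This section proves the main technical theorem. We first show that degrees with respect to a family of grid lines can look, approximately, only a few different ways.

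For $L\subseteq\LL_{uv}$ and $w\in\{u,v\}$, let $\deg_L(p)$ be the number of lines of $L$ through $p$. Define $f_L:\Omega_w\to[0,1]$ by $f_L(p)=\deg_L(p)/(2m)$. Write $\|f\|=(\mathbb{E}f^2)^{1/2}$.

\begin{lemma}\label{lem:net}
For each pair $uv$ and each $w\in\{u,v\}$, there is a set $\NN_{uv,w}$ of $\exp(O(H\log Q/Q^4))$ functions $\Omega_w\to[0,1]$ such that every $L\subseteq\LL_{uv}$ has some $g\in\NN_{uv,w}$ with $\|f_L-g\|\le2Q^{-3}$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the incidence matrix with rows $\Omega_w$ and columns $\LL_{uv}$. The diagonal entries of $\Gamma\Gamma^{\top}$ are at most $2m$. Two points share at most one line, so the off-diagonal part $W$ is a $0/1$ matrix, with at most $2mh$ ones per row. The squared eigenvalues of $W$ thus sum to at most $2mhG$.

Let $\mathcal{V}$ be the span of the eigenvectors of $W$ with eigenvalue greater than $m$. Then
\[ \dim\mathcal{V}\le 2hG/m=2h^2H/m\le2H/Q^4. \]
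Every Euclidean unit vector $z\perp\mathcal{V}$ satisfies $|\Gamma^\top z|^2\le3m$. Hence the component of $\Gamma\mathbf{1}_L$ orthogonal to $\mathcal{V}$ has squared Euclidean length at most $3m|L|\le3m^2H$. Dividing by $(2m)^2G$ shows that $f_L$ is within $\|\cdot\|$-distance $h^{-1/2}=Q^{-3}$ of its projection to $\mathcal{V}$.

That projection lies in the $\|\cdot\|$-unit ball of $\mathcal{V}$, which has a $Q^{-3}$-net of size at most $(3Q^3)^{\dim\mathcal{V}}$. Clip the functions of this net to $[0,1]$. Clipping does not increase their distance to $f_L$.
\end{proof}

Now set $m=MQ^{16}$ and $t=H/M=Q^{33}$. For each variable $w$ and type $j$, let the \emph{batch} $P_{w,j}$ consist of $t$ independent uniform \emph{samples} from $\Omega_w$, counted with multiplicity. There are $2NH$ samples in all. The instance $\LL^*$ contains a line $\ell\in\LL_e$, for $e=uv$, whenever
\begin{equation}\label{eq:instance}
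\big(\{j:\ell\text{ meets }P_{u,j}\},\ \{j:\ell\text{ meets }P_{v,j}\}\big)\in\PP_e.
\end{equation}
There are at most $N^2mH\le Q^{53}$ grid lines, and their coefficients are bounded by $Q^{O(1)}$.

\begin{theorem}\label{thm:embed}
Let $\alpha=10^{-5}$.
\begin{enumerate}
\item[(i)] If the system has a transversal of width $d$, then $\LL^*$ is pierced by at most $2Ndt$ samples.
\item[(ii)] If the system is not evadable, then with probability $1-o(1)$ no set of at most $\alpha NMt$ points of $\R^2$ pierces $\LL^*$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (i), take the batches $P_{w,j}$ with $j\in T_w$.

For (ii), call a point a \emph{candidate} if it is the intersection of two grid lines, or the point of a grid line at $x=0$. It suffices to consider piercing sets made of candidates. Let $\mathcal{Y}$ be the collection of sets of at most $\alpha NMt=\alpha NH$ candidates. Then $|\mathcal{Y}|\le Q^{106\alpha NH}$.

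Fix a total order on all batches. The \emph{batches of} a tuple $(u,v,A,B)$ are $P_{u,j}$ for $j\in A$ and $P_{v,j}$ for $j\in B$, taken in this order.

\paragraph{Records.}
An \emph{entry} is a tuple $(u,v,A,B,w,j,g,\lambda)$ in which $P_{w,j}$ is one of the batches of $(u,v,A,B)$, the function $g$ belongs to $\NN_{uv,w}$, and $\lambda\in[2/Q,1]$ is a power of two. We say that the entry \emph{names} $(w,j)$. A \emph{record} is a sequence of entries that names each $(w,j)$ at most $Q$ times. A record has at most $2NMQ$ entries. By Lemma~\ref{lem:net}, the number of records is $\exp(O(H\log^2Q/Q^2))\le e^{H/Q}$.

A record defines a sequence of containers. Start with $C_{w,j}=\Omega_w$, and let each entry delete $\{p\in C_{w,j}:g(p)\ge\lambda\}$ from the container that it names. Let $D_{w,j}$ be everything deleted from $C_{w,j}$. These sets depend only on the record, and not on the samples.

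Given a record and a set $Y\in\mathcal{Y}$, we also attach a family $L$ of lines to each entry. It consists of the lines that
\begin{itemize}
\item belong to $\LL_{uv}(A,B)$, for the containers just before the entry;
\item avoid $Y$; and
\item meet every batch of $(u,v,A,B)$ that precedes $P_{w,j}$.
\end{itemize}
If $\|f_L-g\|\le2Q^{-3}$, the \emph{exceptional set} of the entry is $\{p\in\Omega_w:|f_L(p)-g(p)|>1/Q\}$. Otherwise it is empty. In both cases it has at most $4G/Q^4$ points.

Let $Z_{w,j}$ be the union of the exceptional sets of the entries that name $(w,j)$. Then $|Z_{w,j}|\le G/Q$. Crucially, $Z_{w,j}$ is determined by $Y$, the record, and the batches that \emph{precede} $P_{w,j}$.

\paragraph{Three events.}
With probability $1-o(1)$, all of the following hold.
\begin{enumerate}
\item[(E1)] No line of $\LL_{uv}$ contains more than $\log Q$ samples of one batch of $u$ or $v$.
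\item[(E2)] For every record, $\sum_{w,j}|P_{w,j}\cap D_{w,j}|\ge\sum_{w,j}t|D_{w,j}|/G-NH/100$.
\item[(E3)] For every record and every $Y\in\mathcal{Y}$, $\sum_{w,j}|P_{w,j}\cap Z_{w,j}|\le NH/100$.
\end{enumerate}
For (E1), a sample lies on a given line with probability $1/H$, and $t\le H$. So a given line and batch fail with probability at most $1/\lceil\log Q\rceil!=Q^{-\omega(1)}$.

For (E2), Hoeffding's inequality bounds the failure probability for one record by $e^{-NH/10^4}$. This beats the number of records.

For (E3), fix the record and $Y$, and expose the batches in order. Conditioned on the past, each sample lands in its set $Z_{w,j}$ with probability at most $1/Q$. So the failure probability is at most $2^{2NH}Q^{-NH/100}$. Multiplying by $e^{H/Q}Q^{106\alpha NH}$ leaves $o(1)$.

\paragraph{Building the containers.}
Assume (E1)--(E3), and suppose that some $Y\in\mathcal{Y}$ pierces $\LL^*$. We will show that the system is evadable. Start with $C_{w,j}=\Omega_w$, and repeat the following round for as long as possible.

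Choose a constraint $e=uv$ and a pair $(A,B)\in\PP_e$ such that at least $\varphi_0mH$ lines of $\LL_{uv}(A,B)$ avoid $Y$. Starting from these lines, go through the batches of $(u,v,A,B)$ in order, each time keeping only the lines that meet the batch. A line surviving to the end would belong to $\LL^*$ and avoid $Y$, which is impossible. So there is a first batch $P_{w,j}$ at which less than a $\theta$ fraction of the current family $L$ survives. By~\eqref{eq:phi}, $|L|=\varphi mH$ with $\varphi\ge Q^{-1/2}$.

Let $C=C_{w,j}$, and choose $g\in\NN_{uv,w}$ with $\|f_L-g\|\le2Q^{-3}$. Every line of $L$ is dense in $C$, so $\mathbb{E}[f_L\mathbf{1}_C]\ge\gamma\varphi/2$. Hence $\mathbb{E}[g\mathbf{1}_C]\ge\gamma\varphi/3$. Lemma~\ref{lem:level} gives $\lambda$ and $R\subseteq C$ with
\[ |R|\ge G/Q,\qquad \frac{\varphi}{\lambda}\le\frac{12\log Q}{\gamma}\cdot\frac{|R|}{G}. \]
Delete $R$ from $C_{w,j}$, and append $(u,v,A,B,w,j,g,\lambda)$ to the record. Note that $L$ is exactly the family attached to this entry.

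We bound the number of samples of $P_{w,j}$ in $R$. By (E1), the sum of $f_L$ over the batch is at most $\theta|L|\log Q/(2m)=\theta\varphi H\log Q/2$. A point of $R$ outside the exceptional set has $f_L\ge\lambda-1/Q\ge\lambda/2$. So the number of samples at such points is at most
\begin{equation}\label{eq:few}
\frac{\theta\varphi H\log Q}{\lambda}\ \le\ 240\,\theta M^2\log^2Q\cdot\frac{t|R|}{G}\ \le\ \frac{t|R|}{200G}.
\end{equation}

\paragraph{Finishing the proof.}
Each round deletes at least $G/Q$ points of a container. So the process stops, and its entries form a record. The sets $R$ deleted from one container are disjoint. By~\eqref{eq:few}, at most $t/200$ samples of each batch lie in $D_{w,j}\setminus Z_{w,j}$, which makes at most $NH/100$ samples in all. Together with (E2) and (E3), this gives
\[ \sum_{w,j}t|D_{w,j}|/G\le0.03NH,\qquad\text{that is,}\qquad\sum_{w,j}|D_{w,j}|\le0.03NMG. \]

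Since no further round is possible, each $\LL_e$ has fewer than $4^M\varphi_0mH=mH/10$ lines that avoid $Y$ and have their profile in $\PP_e$. By Lemma~\ref{lem:grid}, the pairs $(e,\ell)$ in which $\ell$ meets $Y$ have mass at most
\[ |Y|\cdot\frac2N\cdot\frac{2m}{mH}\le4\alpha. \]
Both hypotheses of Lemma~\ref{lem:decode} hold, so the system is evadable.
\end{proof}

\section{Specific Results}

We now apply Theorem~\ref{thm:embed}, first to a trivial pattern system and then to those of Lemma~\ref{lem:pattern}.

\subsection{Weak nets}

\begin{theorem}\label{thm:net}
For every sufficiently small $\eps>0$, there is a finite set $P\subset\R^2$ for which every weak $\eps$-net with respect to lines has size $\Omega(\frac1\eps\log\frac1\eps/\log\log\frac1\eps)$.
\end{theorem}
\begin{proof}
Let $Q=\lfloor(12\eps)^{-1/33}\rfloor$, let $N=1$, and let $M$ be the largest integer allowed by~\eqref{eq:range}. Use a single constraint $e=uv$ with $\PP_e=\{(A,B):|A|\ge M/2\}$. This system is not evadable.

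Let $P$ be the set of points sampled from $\Omega_u$, so that $|P|\le H=MQ^{33}$. Some point is sampled seven times with probability at most $G(H/G)^7\le Q^{40}Q^{-42}$. Fix an outcome in which this does not happen and Theorem~\ref{thm:embed}(ii) holds. Every line of $\LL^*$ then contains at least $M/12\ge\eps|P|$ points of $P$. So a weak $\eps$-net pierces $\LL^*$, and it has more than $\alpha MQ^{33}=\Omega(M/\eps)$ points.
\end{proof}

\subsection{Lines and other thin objects}

\begin{theorem}\label{thm:lines}
Consider MPS for $n$ lines in $\R^2$.
\begin{enumerate}
\item[(i)] For every constant $\eta>0$, there is no polynomial-time $(\log n)^{1-\eta}$-approximation algorithm unless $\NP=\ZPP$.
\item[(ii)] For some constant $c>0$, there is no polynomial-time $(c\log n/(\log\log n)^2)$-approximation algorithm unless $\NP\subseteq\ZPTIME(n^{O(\log\log n)})$.
\end{enumerate}
\end{theorem}
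\begin{proof}
Given a formula of size $s$, apply Fact~\ref{fact:lc} with $\delta=(\log s)^{-3}$. Then apply Lemma~\ref{lem:pattern} with some $M\le\lceil\log s\rceil$, so that $\delta<1/(2M^2)$. Finally, construct $\LL^*$, which has $n\le Q^{53}$ lines. If the formula is satisfiable, the optimum is always at most $2Ndt$. Otherwise it exceeds $\alpha NMt$ with probability $1-o(1)$. The gap is $\alpha M/(2d)$.

For (i), use Fact~\ref{fact:lc}(b) with exponent $\eta/2$. Take $M=\lfloor\log s/\log\log s\rfloor$ and $Q=s^C$, with the constant $C$ large enough for~\eqref{eq:range}. The construction takes polynomial time, and $d=O((\log s)^{\eta/2})$. So the gap exceeds $(\log Q^{53})^{1-\eta}$ for large $s$.

For (ii), use Fact~\ref{fact:lc}(a). Take $M=\lceil\log s\rceil$ and $Q=s^{\lceil C\log\log s\rceil}$, again with $C$ large. Now $d=O(\log\log s)$, and the gap is $\Omega(\log s/\log\log s)=\Omega(\log Q/(\log\log Q)^2)$.

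In either case, an algorithm whose ratio is below the gap yields a satisfiability test that never rejects a satisfiable formula and rarely accepts an unsatisfiable one. Using self-reducibility to find and verify an assignment makes the test zero-error.
\end{proof}

The lines of $\LL^*$ can be shortened and thickened without changing the optimum.

\begin{lemma}\label{lem:thick}
Consider distinct lines $y=ax+b$ with integer coefficients $|a|,|b|\le K$, where $K\ge2$. Replace each line $\ell$ by a set that contains the part of $\ell$ over $|x|\le2K$ and lies within vertical distance $\kappa=1/(10K)$ of $\ell$. Then the piercing number does not change.
\end{lemma}
\begin{proof}
All crossings of the lines have $|x|\le2K$, so the piercing number does not increase. Conversely, suppose that a point $(x,y)$ is within vertical distance $\kappa$ of several of the lines. Their slopes are distinct, since parallel lines are at vertical distance at least~1. For any three of them, the determinant with rows $(a_i,b_i,1)$ equals the determinant with rows $(a_i,\,a_ix+b_i-y,\,1)$. It is therefore an integer of absolute value at most $6K\kappa<1$, so it is zero. Hence all of these lines are concurrent.
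\end{proof}

\begin{corollary}\label{cor:thin}
Theorem~\ref{thm:lines} also holds for segments, for triangles, and for arbitrarily oriented rectangles in $\R^2$.
\end{corollary}

\subsection{Art galleries}

The next step is the ``spike box'' reduction of Brod\'en, Hammar, and Nilsson~\cite{BHN01}. We include it to confirm that it preserves the optimum exactly.

\begin{corollary}\label{cor:gallery}
Theorem~\ref{thm:lines} also holds for guarding a simple polygon with $n$ vertices by the fewest point guards.
\end{corollary}
\begin{proof}
Take a nonempty set of lines as in Lemma~\ref{lem:thick}, and the box $[-3K,3K]\times[-5K^2,5K^2]$. For each line $\ell$, attach a triangular spike to the right side of the box. Its base is centered on $\ell$ and has half-length $\kappa/(7K)$. Its tip is the point of $\ell$ with $x=3K+1$. Distinct lines are at vertical distance at least~1 for $x\ge3K$, so the spikes are disjoint. The result is a simple polygon with three vertices per line and four more.

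A guard on $\ell$ inside the box sees the whole box and the whole spike of $\ell$. So an optimal piercing set, which can be taken inside the box, guards the polygon. Conversely, the tip of the spike of $\ell$ is visible only from points within vertical distance $\kappa$ of $\ell$. By Lemma~\ref{lem:thick}, every guard set yields a piercing set that is no larger.
\end{proof}

\begin{remark}\label{rmk:infinity}
The small piercing set in Theorem~\ref{thm:embed}(i) consists of samples. So Theorem~\ref{thm:lines} also holds for the discrete hitting set problem with given points and lines. It does \emph{not} directly apply to point-line cover. Grid lines have few slopes, and so a few points at infinity pierce all of them. The next section deals with this.
\end{remark}

\section{Point-Line Cover}\label{sec:plc}

Map the line $y=ax+b$ to the point $(a,b)$. A set of these points is collinear exactly when the corresponding lines have a common point in the projective plane. So we need a version of Theorem~\ref{thm:embed} that allows points at infinity.

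We obtain it by making the sample smaller than the number of slopes. This forces a larger grid. In return, the containers can be described by small parts of the sample, as in the usual container method~\cite{BMS15,ST15}, and Lemma~\ref{lem:net} is not needed.

Set $m=Q^{60M}$, $t=m/Q$, $S=Q^3$, and $\mu=t/(SH)=Q^{-21}$. A batch $P_{w,j}$ is now the multiset union of $S$ \emph{sub-batches}. Each sub-batch contains each point of $\Omega_w$ independently with probability $\mu/h$, so its expected size is $t/S$. If some sub-batch has more than $2t/S$ points, let $\LL^*$ be empty. Otherwise define $\LL^*$ by~\eqref{eq:instance}. It has $Q^{O(M)}$ lines.

\begin{theorem}\label{thm:proj}\leavevmode
\begin{enumerate}
\item[(i)] If the system has a transversal of width $d$, then $\LL^*$ is pierced by at most $4Ndt$ points.
\item[(ii)] If the system is not evadable, then with probability $1-o(1)$ no set of at most $NMt/1000$ points of the projective plane pierces $\LL^*$.
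\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) is proved as before.

\paragraph{Records.}
An entry now consists of $(u,v,A,B,w,j,\lambda)$ and a list of $r\le2M$ sets, each of at most $2t/S$ points of $\Omega_u\cup\Omega_v$. Let $L$ be the family of lines in $\LL_{uv}(A,B)$ that meet every listed set. Define
\begin{equation}\label{eq:g}
g(p)=\min\{1,\ \deg_L(p)/(4m\mu^r)\}\qquad(p\in\Omega_w).
\end{equation}
The entry deletes $\{p\in C_{w,j}:g(p)\ge\lambda\}$ from $C_{w,j}$. As before, a record names each $(w,j)$ at most $Q$ times, and it determines the deleted sets $D_{w,j}$. Since $\log G=O(M\log Q)$, the logarithm of the number of records is
\[ O\big(NMQ\cdot M(t/S)\cdot M\log Q\big)=o(NMt). \]

\paragraph{Three events.}
With probability $1-o(1)$, all of the following hold.
\begin{enumerate}
\item[(F1)] Each sub-batch has at most $2t/S$ points, and at most $\log Q$ of them lie on any grid line. At most $NMt/1000$ pairs of samples coincide.
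\item[(F2)] For every record, $\sum_{w,j}|P_{w,j}\cap D_{w,j}|\ge\sum_{w,j}t|D_{w,j}|/G-NMt/100$.
\item[(F3)] Consider any pair $uv$, any $r\le2M$ distinct sub-batches of $u$ and $v$, and any projective point $z$. Count the lines of $\LL_{uv}$ through $z$ that meet each of these sub-batches at a point other than~$z$. The count is at most $4m\mu^r$ if $z$ is finite, and at most $2H\mu^r$ in all cases.
\end{enumerate}
In (F1), the size bound is a Chernoff bound. A given line and sub-batch violate the second bound with probability at most $\mu^{\log Q}=Q^{-\omega(M)}$. The expected number of coinciding pairs is at most $NM^2t^2/G=o(NMt)$.

In (F2), a Chernoff bound gives failure probability $e^{-\Omega(NMt)}$ for each record.

In (F3), at most $2m$ lines of $\LL_{uv}$ pass through a finite point, and at most $H$ through a point at infinity. These lines are disjoint away from $z$. So they qualify independently, each with probability at most $\mu^r$. Since $m\mu^r\ge Q^{18M}$, a Chernoff bound gives failure probability $\exp(-\Omega(Q^{18M}))$. Only points $z$ on two or more lines need to be considered, so there are $Q^{O(M)}$ cases.

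\paragraph{Building the containers.}
Assume (F1)--(F3), and suppose that $Y$ pierces $\LL^*$ with $|Y|\le NMt/1000$. Call a constraint $e$ \emph{light} if at most $Mt/50$ points of $Y$ lie on lines of $\LL_e$. By Lemma~\ref{lem:grid}(ii) and Markov's inequality, the other constraints have total probability at most $0.1$.

Start with $C_{w,j}=\Omega_w$, and repeat the following round for as long as possible. Choose a light constraint $e=uv$ and $(A,B)\in\PP_e$ such that $L_0=\LL_{uv}(A,B)$ has at least $\varphi_0mH$ lines. Go through the batches of $(u,v,A,B)$. Given $L_r$, choose the sub-batch of the next batch whose points outside $Y$ meet the most lines of $L_r$. Let $L_{r+1}$ be the family of those lines. Stop at the first batch for which $|L_{r+1}|<\theta\mu|L_r|$.

We claim that such a batch exists. Otherwise, by~\eqref{eq:phi}, the final family $L_r$ has at least $Q^{-1/2}\mu^rmH$ lines, all of them in $\LL^*$. Each contains a point $z\in Y$, and it meets the chosen sub-batches at points outside $Y$. By (F3) there are at most $(Mt/50)\cdot2H\mu^r\le(M/Q)\mu^rmH$ such lines, a contradiction.

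Let $P_{w,j}$ be the batch where we stop. Write $L=L_r$ and $|L|=\varphi\mu^rmH$, so that $\varphi\ge Q^{-1/2}$. Let $C=C_{w,j}$, and define $g$ by~\eqref{eq:g}.

By (F1), each line of $L$ has at least $\gamma h-2M\log Q\ge\gamma h/2$ points of $C$ that belong to none of the $r$ chosen sub-batches. By (F3), $g$ equals $\deg_L/(4m\mu^r)$ at such points. Hence $\mathbb{E}[g\mathbf{1}_C]\ge\gamma\varphi/8$. Lemma~\ref{lem:level} gives $\lambda$ and $R\subseteq C$ with
\[ |R|\ge G/Q,\qquad\frac\varphi\lambda\le\frac{32\log Q}{\gamma}\cdot\frac{|R|}G. \]
Delete $R$ from $C_{w,j}$. The entry for this round lists the parts of the $r$ chosen sub-batches that lie outside $Y$.

By the stopping rule and (F1), the samples of $P_{w,j}$ outside $Y$ have total $L$-degree at most
\[ S\cdot\theta\mu|L|\log Q=\theta\varphi tm\mu^r\log Q. \]
Each point of $R$ has $L$-degree at least $4\lambda m\mu^r$. So the number of samples of this batch in $R\setminus Y$ is at most
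\[ \frac{\theta\varphi t\log Q}{4\lambda}\ \le\ 160\,\theta M\log^2Q\cdot\frac{t|R|}G\ \le\ \frac{t|R|}{200G}. \]

\paragraph{Finishing the proof.}
As before, the process stops and produces a record. In total, at most $NMt/100$ samples lie in the sets $D_{w,j}\setminus Y$ of their own batches. By (F1), at most $NMt/500$ samples lie at points of $Y$. So (F2) gives $\sum_{w,j}|D_{w,j}|\le0.03NMG$.

For each light $e$, fewer than $4^M\varphi_0mH=mH/10$ lines have their profile in $\PP_e$. The other constraints contribute mass at most $0.1$. By Lemma~\ref{lem:decode}, the system is evadable.
\end{proof}

\begin{theorem}\label{thm:plc}
Consider covering $n$ points in $\R^2$ by the fewest lines.
\begin{enumerate}
\item[(i)] There is no polynomial-time constant-factor approximation algorithm unless $\NP=\ZPP$.
\item[(ii)] For some constant $c>0$, there is no polynomial-time $(c\sqrt{\log n}/(\log\log n)^{3/2})$-approximation algorithm unless $\NP\subseteq\ZPTIME(2^{(\log n)^{O(1)}})$.
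\end{enumerate}
\end{theorem}
\begin{proof}
Apply Fact~\ref{fact:lc}(a) with $\delta=1/(3M^2)$, then Lemma~\ref{lem:pattern} and Theorem~\ref{thm:proj}, and dualize. We have $d=O(\log M)$, so the gap is $M/(4000d)=\Omega(M/\log M)$. The construction takes time $Q^{O(M)}$ and never errs on satisfiable formulas.

For (i), let $M$ be a large constant and $Q=s^{O(1)}$. For (ii), let $M=\lceil\log s\rceil$ and $Q=s^{O(\log\log s)}$. Then $\log n=O(\log^2s\log\log s)$, and the gap is $\Omega(\log s/\log\log s)$. Conclude as in Theorem~\ref{thm:lines}.
\end{proof}

\section{Conclusion}

Once objects may be thin and arbitrarily oriented, geometry helps very little with piercing. Lines in the plane come within $\log\log$ factors of general set systems in approximability, and of the Haussler--Welzl bound for $\eps$-nets. Several questions are left open.
\begin{itemize}
\item Do $\eps$-nets for lines require $\Omega(\frac1\eps\log\frac1\eps)$ points? Our construction loses a $\log\log$ factor, because it places about one sample on an average grid line.
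\item Is point-line cover hard to approximate within $(\log n)^{1-\eta}$? The obstacle to our method is the small number of slopes in a grid (Remark~\ref{rmk:infinity}).
\item Can the reductions be derandomized, so that the lower bounds rest on $\mathsf{P}\ne\NP$?
\item Is there a sublogarithmic approximation for piercing segments whose directions come from a set of size $n^{o(1)}$?
\end{itemize}

\end{document}
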